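\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\ab}{\mathrm{ab}}

\DeclareMathOperator{\bea}{b}
\DeclareMathOperator{\nbea}{nb}

\begin{document}

\title[The second term in the enumeration of $d$-generator $p$-groups]{On the second term in the enumeration of $d$-generator $p$-groups and of Beauville $p$-groups}
\author{Claude}
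\date{Autonomous unpublished manuscript}

\keywords{Finite $p$-groups; enumeration; normal subgroup growth; Beauville groups}

\begin{abstract}
For a fixed prime $p$ and $d\ge 2$, we prove that the logarithm to base $p$ of the number of $d$-generator groups of order $p^n$ is
\[
\frac{d-1}{2}\,n^2-\frac{n^2}{(\log\log n)^{1+o(1)}}.
\]
Thus the error in the leading approximation cannot be reduced by any power of $\log n$. With $d=2$, the same formula holds for Beauville groups and for non-Beauville groups, at every prime.
\end{abstract}

\maketitle

\section{Introduction}

Beauville surfaces of unmixed type are the rigid complex surfaces obtained by dividing a product of two curves of genus at least $2$ by a free diagonal action of a finite group $G$, where each curve is a $G$-cover of the projective line with three branch points. The groups that occur are called \emph{Beauville groups\/}. They are the non-trivial finite groups having two generating pairs $(u_1,v_1)$ and $(u_2,v_2)$ such that
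\[
\langle g_1\rangle^g\cap\langle g_2\rangle=1
\quad\text{whenever $g_i\in\{u_i,v_i,u_iv_i\}$ and $g\in G$.}
\]

Fuertes, Gonz\'alez-Diez and Jaikin-Zapirain \cite{FGJ} suggested that most $2$-generator $p$-groups of large order should have this property. Let $\bea(p^n)$ and $\nbea(p^n)$ count the isomorphism classes of Beauville and of non-Beauville $2$-generator groups of order $p^n$. Fern\'andez-Alcober, G\"ul and Vannacci \cite{FGV} proved that both numbers are at least $p^{n^2/4+o(n^2)}$ if $p\ge5$, and raised the problem of the primes $2$ and $3$.

Behind these questions lies a more basic one: how large is the number $f_d(p^n)$ of groups of order $p^n$ that can be generated by $d$ elements? If the number of generators is unrestricted, the logarithm to base $p$ of the count is asymptotic to $\frac{2}{27}n^3$ by the theorem of Higman and Sims \cite{Hi,Si}. It is now known to be $\frac{2}{27}n^3-\frac49n^2+O(n)$, by work of Li and Qiao \cite{LQ}; see also Su and Xia \cite{SX}. For fixed $d\ge 2$, the logarithm has order $n^2$ (see Mann \cite{Ma}, and Lubotzky \cite{Lu} for arbitrary finite groups). The sharpest published estimates that we know of are due to Jaikin-Zapirain \cite{J}:
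\begin{equation}
\label{jaikin}
\frac{d-1}{4}\,n^2+o(n^2)\le \log_p f_d(p^n)\le \frac{d-1}{2}\,n^2+o(n^2).
\end{equation}

In this paper we go beyond the leading term and find the size of the second one, up to a factor $\log\log\log n$. In contrast with the unrestricted case, it is only slightly smaller than the first.

\begin{main}
Let $p$ be a prime and let $d\ge2$. There are constants $c_1,c_2>0$, depending only on $p$ and $d$, such that
\[
\frac{c_1\,n^2}{\log\log n\,\log\log\log n}
\le
\frac{d-1}{2}\,n^2-\log_p f_d(p^n)
\le
\frac{c_2\,n^2}{\log\log n}
\]
for all sufficiently large $n$. If $d=2$, both inequalities remain true when $f_2(p^n)$ is replaced by $\bea(p^n)$ or by $\nbea(p^n)$.
\end{main}

The same estimates hold for the number of normal subgroups of index $p^n$ in the free group $F$ of rank $d$, which is what we actually count.

The first inequality is the main part of the theorem. As in \cite{J}, we reach a normal subgroup through a chain of normal subgroups with successive indices $p$, and there are at most about $p^{(d-1)i}$ choices at the $i$th step. We prove that no chain can make essentially free choices for long. To see this, we tensor the relation module $N^{\ab}$ of each term $N$ of the chain with a generic unipotent module with $j$ layers, and we measure how far the coinvariants fall short of their largest possible size. Two facts about this defect are proved in Section \ref{sec:generic}. First, for \emph{every\/} $N$ under consideration it is of order at least $n$ when $j$ is a suitable $t=O(\log\log n\,\log\log\log n)$. Second, an unconstrained step of the chain passes some of the defect from $j+1$ layers to $j$ layers. When it arrives at $j=1$, the group $F/N$ has too few central extensions. Consequently a positive proportion of the steps are confined to subspaces whose dimension falls short of $(d-1)i$ by a fixed multiple of $n/t$.

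The first fact comes from a property of free Lie algebras, established in Section \ref{sec:lie}: an ideal of codimension $n$ degenerates to an ideal modulo which every non-zero monomial involves only $O(\log^2n)$ different generators. We apply it to a subgroup of $F$ of index about $\log^3n$, and this is where the iterated logarithms come from. The second inequality of the Main Theorem follows from a direct construction, given in Section \ref{sec:families}, and the counting is completed in Section \ref{sec:asymptotics}.

Two questions are left open. We expect that the factor $\log\log\log n$ can be removed, but our method does not achieve this: the factor reflects the Loewy length of the group algebra of a $d$-generator $p$-group. Also, our estimates are not fine enough to decide whether $\bea(p^n)/f_2(p^n)$ tends to $1$.

Throughout, $p$ and $d$ are fixed and implied constants may depend on them. We write $\K$ for the algebraic closure of $\F_p$, and $M_G$ for the coinvariants of a module $M$ over a group or Lie algebra $G$. Groups act on $N^{\ab}$ by conjugation, and actions on tensor products are diagonal.

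\section{Ideals of finite codimension in free Lie algebras}
\label{sec:lie}

We begin with a statement about multilinear forms on a finite-dimensional $\K$-vector space $V$. The following notion goes back to Nisan \cite{Ni}.

\begin{dfn}
A $c$-linear form $\psi$ on $V$ has \emph{width at most $n$\/} if, for every $0<i<c$, the induced bilinear form on $V^{\otimes i}\times V^{\otimes(c-i)}$ has rank at most $n$.
\end{dfn}

This property is preserved by restricting to a subspace, and by fixing some of the first or some of the last arguments. Forms of small width lend themselves to induction by halving the number of arguments, as in the work of Forbes and Shpilka \cite{FS} on identity testing.

\begin{lem}
\label{width}
Let $\psi$ be a non-zero $c$-linear form on $V$ of width at most $n$, where $n\ge1$. Then $\psi$ has non-zero restriction to some subspace of dimension at most $1+\lceil\log_2c\rceil\log_2n$.
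\end{lem}

\begin{proof}
We use induction on $c$, the case $c=1$ being clear. Replace $V$ by a subspace of least dimension $u$ on which $\psi$ is non-zero. Then $\psi$ vanishes on every hyperplane of $V$. Write $c=c'+c''$ with $1\le c',c''\le\lceil c/2\rceil$, and let $\sigma$ be the integer part of $1+(\lceil\log_2c\rceil-1)\log_2n$. It suffices to show that $\rho=u-\sigma$ is at most $\log_2n$, so assume that $\rho>0$.

Call a pair $(S,T)$ of $\sigma$-dimensional subspaces \emph{good\/} if $\psi$ is non-zero on $S^{c'}\times T^{c''}$. Good pairs exist. Indeed, fix the last $c''$ arguments so as to leave a non-zero form, and obtain $S$ from the induction hypothesis; then fix the first $c'$ arguments in $S$ so as to leave a non-zero form, and obtain $T$ in the same way. A good pair satisfies $S+T=V$. Hence $u\le2\sigma$, that is, $2\rho\le u$.

Given a basis $v_1,\ldots,v_u$ of $V$ and a subset $I\subseteq\{1,\ldots,2\rho\}$ of size $\rho$, put
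\[
S_I=\langle v_i\mid i\notin I\rangle,
\qquad
T_I=\langle v_i\mid i\in I\text{ or }i>2\rho\rangle.
\]
Since $GL(V)$ is transitive on the pairs of $\sigma$-dimensional subspaces with sum $V$, the bases for which $(S_I,T_I)$ is good form a non-empty open subset of the irreducible variety of all bases. So there is a basis that works for all $I$ simultaneously. Choose $\alpha_I\in S_I^{\otimes c'}$ and $\beta_I\in T_I^{\otimes c''}$ with $\psi(\alpha_I\otimes\beta_I)\ne0$. If $I\ne J$ and $i\in I\smallsetminus J$, then $S_I+T_J$ does not contain $v_i$, and so $\psi(\alpha_I\otimes\beta_J)=0$. It follows that $n\ge\binom{2\rho}{\rho}\ge2^\rho$.
\end{proof}

Now let $V$ have basis $a_1,\ldots,a_r$, and let $\ff=\bigoplus_{c\ge1}\ff_c$ be the free Lie algebra on $V$. Let $\mathcal B$ be the Borel subgroup of $GL(V)$ that stabilises all the subspaces $\langle a_i,\ldots,a_r\rangle$. A $\mathcal B$-invariant ideal of $\ff$ is graded by the multidegree $\alpha=(\alpha_1,\ldots,\alpha_r)$ in $a_1,\ldots,a_r$. For $n\ge2$ we set
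\[
w=w(n)=1+(\lceil\log_2n\rceil+1)\log_2n.
\]
Observe that a graded ideal of codimension at most $n$ contains $\ff_c$ for all $c>n$.

\begin{pro}
\label{support}
Let $\ii$ be a $\mathcal B$-invariant ideal of $\ff$ of codimension at most $n$, and put $L=\ff/\ii$. If $L_\alpha\ne0$, then $\alpha$ has at most $w$ non-zero entries.
\end{pro}

\begin{proof}
Let $c\le n$ be the total degree of $\alpha$. Take a non-zero linear form $\varphi$ on $L$ that vanishes on all components other than $L_\alpha$. Then
\[
\psi(v_1,\ldots,v_c)=\varphi\big([v_1,[v_2,\ldots,[v_{c-1},v_c]\ldots]]\big)
\]
is non-zero. It has width at most $n$, since it depends on $v_{i+1},\ldots,v_c$ only through their commutator in $L$.

Let $u$ be the integer part of $1+\lceil\log_2n\rceil\log_2n$; we may assume that $u<r$. By Lemma \ref{width}, the $u$-dimensional subspaces on which $\psi$ is non-zero form a non-empty open subset of the Grassmannian. Hence one of them has a basis of the form
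\[
a_i+\sum_{j>u}\mu_{ij}a_j,\qquad 1\le i\le u.
\]
For $j>u$, let $g_j\in\mathcal B$ send $a_i$ to $a_i+\mu_{ij}a_j$ for $i\le u$, and fix $a_{u+1},\ldots,a_r$. Then there is a commutator $y\in L$ in $a_1,\ldots,a_u$ such that $\varphi(g_{u+1}\cdots g_ry)\ne0$.

As an operator on $L$, write $g_j=\sum_{l\ge0}g_{j,l}$, where $g_{j,l}$ raises the degree in $a_j$ by $l$. These operators preserve the degree in $a_{j'}$ for all other $j'>u$, and $g_{j,0}$ is the identity. Since $g_j$ and $g_{j'}$ commute, so do $g_{j,l}$ and $g_{j',l'}$ for $j\ne j'$. Put $J=\{j>u\mid\alpha_j\ne0\}$. By the choice of $\varphi$, we have $\prod_{j\in J}g_{j,\alpha_j}\,y\ne0$. Consequently the elements
\[
\prod_{j\in I}g_{j,\alpha_j}\,y,\qquad I\subseteq J,
\]
are all non-zero. Their degrees in $(a_{u+1},\ldots,a_r)$ are different, so $2^{|J|}\le n$. Thus $\alpha$ has at most $u+\log_2n\le w$ non-zero entries.
\end{proof}

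For $\lambda=(\lambda_1,\ldots,\lambda_s)\in(V^*)^s$, let $Q_\lambda$ be the $\ff$-module with basis $e_0,e_1,\ldots,e_s$ on which $v\in V$ acts by
\[
ve_0=\sum_{l=1}^s\lambda_l(v)e_l,\qquad ve_1=\cdots=ve_s=0.
\]
If $M'$ is a submodule of finite codimension in an $\ff$-module $M$, then
\begin{equation}
\label{generators}
\dim M'_\ff\le\dim M_\ff+r\dim M/M',
\end{equation}
because $H_1(\ff,M/M')$ is the kernel of the action map $V\otimes M/M'\to M/M'$. For an ideal $\ii$ of codimension $n$, this gives the bound $(s+1)r(n+1)$ for $\dim(\ii\otimes Q_\lambda)_\ff$. We next show that, if $r$ is large, the factor $s+1$ can essentially be deleted. The passage to a $\mathcal B$-invariant ideal imitates the use of generic initial ideals in commutative algebra (see Section 15.9 of \cite{Ei}).

\begin{pro}
\label{lie coinvariants}
Let $\ii$ be a graded ideal of $\ff$ of codimension at most $n$, and let $1\le s\le r$. Then there exists $\lambda\in(V^*)^s$ such that
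\[
\dim(\ii\otimes Q_\lambda)_\ff\le r(n+1)+s(s+1)(wn+1).
\]
\end{pro}

\begin{proof}
Suppose first that $\ii$ is $\mathcal B$-invariant. The ideal of $L=\ff/\ii$ generated by $a_j$ is the sum of the $L_\alpha$ with $\alpha_j\ne0$. By Proposition \ref{support}, the dimensions of these $r$ ideals add up to at most $wn$. So we can choose $s$ different generators $a_{j_1},\ldots,a_{j_s}$ such that the ideal $\mathfrak a$ of $\ff$ that they generate has image of dimension at most $swn/r$ in $L$. Let $\lambda_1,\ldots,\lambda_s$ be the corresponding coordinate forms.

The $\ff$-module $\mathfrak a$ has $s$ generators, so $\dim(\ii\cap\mathfrak a)_\ff\le s+swn$ by \eqref{generators}. Since $Q_\lambda$ has $s+1$ trivial composition factors,
\[
\dim\big((\ii\cap\mathfrak a)\otimes Q_\lambda\big)_\ff\le s(s+1)(wn+1).
\]
On the other hand, each $a_{j_l}$ annihilates $M=\ii/(\ii\cap\mathfrak a)$, and therefore $\nu\otimes e_l=a_{j_l}(\nu\otimes e_0)$ for all $\nu\in M$ and $l\ge1$. Hence $(M\otimes Q_\lambda)_\ff\cong M_\ff$, whose dimension is at most $\dim\ii_\ff\le r(n+1)$. The two bounds together give the result in this case.

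In general, consider the projective variety of all graded ideals $\jj$ such that $\dim\jj_c=\dim\ii_c$ for every $c$. Each of them contains $\ff_{>n}$. Since $V(VQ_\lambda)=0$, the image of $\ff_{>n+2}\otimes Q_\lambda$ in $(\jj\otimes Q_\lambda)_\ff$ is zero. Thus the latter space is the cokernel of
\[
V\otimes(\jj/\ff_{>n+2})\otimes Q_\lambda\longrightarrow(\jj/\ff_{>n+2})\otimes Q_\lambda,
\]
and its dimension is an upper semicontinuous function of $\jj$. By Borel's fixed point theorem, the closure of the $GL(V)$-orbit of $\ii$ contains a $\mathcal B$-invariant ideal. Choose $\lambda$ for this ideal as above. The required inequality then holds on a neighbourhood of it, and so for $g\ii$ with some $g\in GL(V)$. Replacing $\lambda$ by $\lambda\circ g$, we obtain it for $\ii$.
\end{proof}

We close the section by transferring this result to free groups.

\begin{thm}
\label{group coinvariants}
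Let $H$ be a free group of rank $r$, let $N$ be a normal subgroup of index $p^i$ with $i\le n$, and let $1\le s\le r$. Then there is a $\K H$-module $Q_0$ of dimension $s+1$, which is an extension of a trivial module by a trivial module, such that
\[
\dim(N^{\ab}\otimes_\Z Q_0)_H\le 2rn+6s^2wn.
\]
\end{thm}

\begin{proof}
Put $N_c=N\cap\gamma_c(H)$. Then $\mathfrak N=\bigoplus_cN_c/N_{c+1}$ is a graded ideal of index $p^i$ in the free Lie ring $\mathfrak F=\bigoplus_c\gamma_c(H)/\gamma_{c+1}(H)$. Identify $\mathfrak F\otimes\K$ with $\ff$. The image $\ii$ of the map $\mathfrak N\otimes\K\to\ff$ has codimension at most $n$, and the kernel $\operatorname{Tor}_1^\Z(\mathfrak F/\mathfrak N,\K)$ has dimension at most $n$. Choose $\lambda$ for $\ii$ as in Proposition \ref{lie coinvariants}. Then
\begin{align*}
\dim(\mathfrak N\otimes_\Z Q_\lambda)_\ff
&\le(s+1)n+r(n+1)+s(s+1)(wn+1)\\
&\le2rn+6s^2wn.
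\end{align*}

Let $Q_0$ be the space $Q_\lambda$, where $h\in H$ acts as $1+\overline h$ and $\overline h$ is the image of $h$ in $V$. Filter $Y=(N^{\ab}\otimes Q_0)_H$ by letting $Y_c$ be spanned by the images of $N_c\otimes e_0$ and of $N_{c-1}\otimes e_l$ for $l\ge1$, where $N_0=N$. We have $Y_1=Y$. Also $Y_c=0$ for large $c$, since $[N,H,H]\otimes Q_0$ has zero image in $Y$ and $H/N$ is nilpotent. There is a natural surjection from $\mathfrak N\otimes Q_\lambda$ onto $\bigoplus_cY_c/Y_{c+1}$. For $h\in H$, $\nu\in N_c$ and $0\le l\le s$, the relation
\[
[h,\nu]\otimes e_l+\nu\otimes\overline he_l+[h,\nu]\otimes\overline he_l=0
\]
holds in $Y$, where $[h,\nu]=h\nu h^{-1}\nu^{-1}$. The filtration degree assigned to the last term exceeds by one that of the first two. So the surjection factors through $(\mathfrak N\otimes Q_\lambda)_\ff$, and we are done.
\end{proof}

\section{Relation modules with generic coefficients}
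\label{sec:generic}

From now on, $F$ is the free group on $x_1,\ldots,x_d$, and $D_k=\prod_{ip^j\ge k}\gamma_i(F)^{p^j}$ is the $k$th term of its Zassenhaus series. We have $[D_i,D_j]\le D_{i+j}$ and $D_i^p\le D_{pi}$. By a theorem of Lazard \cite{La}, $\bigoplus_kD_k/D_{k+1}$ is the free restricted Lie algebra over $\F_p$ on $d$ generators. Its component of degree $k$ contains that of the free Lie algebra, and both have dimension
\begin{equation}
\label{witt}
d^k/k+O(d^{k/2});
\end{equation}
see Proposition 3.4 of \cite{MRT} for the exact values.

In this section $n$ is a large integer. Choose a subgroup $H$ lying between two consecutive terms of the series, say $D_{k+1}\le H\le D_k$, whose index $p^\kappa$ satisfies
\[
\log^3n\le p^\kappa<p\log^3n.
\]
Then $H$ is normal in $F$, and $k=O(\log\kappa)$ by \eqref{witt}. According to Jennings' theorem \cite{Je}, the Loewy length of the group algebra over $\K$ of a finite $p$-group $G$ is $1+(p-1)\sum_ii\dim D_i(G)/D_{i+1}(G)$. For $G=F/H$, this is at most $1+(p-1)k\kappa$. Let $t$ be twice the Loewy length of $\K[F/H]$, so that
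\begin{equation}
\label{size of t}
t=O(\log\log n\,\log\log\log n),
\end{equation}
and set
\[
s=32dt,\qquad b=(s+1)p^\kappa+1,\qquad e=4t.
\]

\begin{lem}
\label{induced}
Let $N\le H$ be a normal subgroup of $F$ of index $p^i$, with $i\le n$. Then there is a $\K F$-module $Q$ of dimension $b-1$, having a series of length $t$ with trivial action on the factors, such that
\[
\dim(N^{\ab}\otimes Q)_F\le\frac{(b-1)n}{8t}.
\]
\end{lem}

\begin{proof}
The rank $r$ of $H$ satisfies $s\le p^\kappa\le r\le dp^\kappa$. Let $Q$ be induced from the module $Q_0$ of Theorem \ref{group coinvariants}. It is an extension of a free $\K[F/H]$-module by another one, so it has the required series. Furthermore, $(N^{\ab}\otimes Q)_F\cong(N^{\ab}\otimes Q_0)_H$, and
\[
\frac{2rn+6s^2wn}{b-1}\le\frac{2dn}{s}+\frac{6swn}{p^\kappa}=\frac{n}{16t}+O\Big(\frac{tn}{\log n}\Big)\le\frac n{8t}.
\qedhere
\]
\end{proof}

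The module $Q$ depends on $N$. We now construct a single module that specialises to all of these, after they are suitably lifted and enlarged. We work modulo $p^e$ rather than modulo $p$ in order to control the contribution of $p$th powers. The coefficients are chosen so that ranks are computed over a division ring, a device that is also behind the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS}.

Let $\OO$ be the ring of Witt vectors of $\K$. Since $p$ does not divide $b$, there is a primitive $b$th root of unity $\zeta\in\OO$. For a finite family $\xi$ of central indeterminates, specified below, put
\[
\mathbf A=\OO[\xi]\langle u,v\rangle/(uv-\zeta vu),
\qquad
\mathbf C=\OO[\xi,u^b,v^b].
\]
Then $\mathbf A$ is free over the central polynomial subring $\mathbf C$, with basis the $b^2$ monomials $u^\alpha v^\beta$, $0\le\alpha,\beta<b$. Let $X_1,\ldots,X_d$ be the strictly lower triangular $t\times t$ matrices in which every entry below the diagonal is a linear combination of these monomials with its own $b^2$ indeterminate coefficients. These coefficients make up the family $\xi$. We let $x_l$ act on the column space $\mathbf A^t$ as $1+X_l$.

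The localisation $\mathbf C_{(p)}$ is a discrete valuation ring with uniformiser $p$. Define
\[
R=(\mathbf A/p^e\mathbf A)\otimes_{\mathbf C}\mathbf C_{(p)},\qquad\DD=R/pR.
\]
The ring $\DD$ is a central localisation of the skew polynomial ring $\mathbf A/p\mathbf A$. So it is a domain of dimension $b^2$ over the residue field of $\mathbf C_{(p)}$, and therefore a division ring. We write $\ell(M)$ for the length of a right $R$-module $M$; its length over $\mathbf C_{(p)}$ is $b^2\ell(M)$.

The group $F$ acts on $P_t=R^t$ by right $R$-linear maps. For $0\le j\le t$, projection on the first $j$ coordinates defines a quotient module $P_j=R^j$. For $j\ge1$ there is an exact sequence
\begin{equation}
\label{layers}
0\longrightarrow R\longrightarrow P_j\longrightarrow P_{j-1}\longrightarrow0,
\end{equation}
split as a sequence of abelian groups, where $F$ acts trivially on $R$. Put $\overline P_j=P_j/pP_j$. The entries of $X_1$ just below the diagonal are units in $R$, so the first coordinate induces an isomorphism $(\overline P_j)_F\cong\DD$.

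Let $\Gamma$ be the intersection of $H$ with the kernel of the action on $P_t$. The unitriangular group of degree $t$ over $R$ has class less than $t$ and exponent dividing $p^{et}$. Hence $F/\Gamma$ is a finite $p$-group, and
\begin{equation}
\label{index gamma}
|F:\Gamma|=p^{n_0},\qquad\text{where } n_0\le\kappa+etd^t=n^{o(1)}.
\end{equation}

For the rest of the section, $N\le\Gamma$ is a normal subgroup of $F$ of index $p^i$. We write
\[
Y_j(N)=(N^{\ab}\otimes_\Z P_j)_F,\qquad y_j(N)=\ell(Y_j(N)),
\]
and
\[
E(N)=\operatorname{Hom}(N/[N,F],\F_p),\qquad\Lambda(i)=(d-1)i+de.
\]
The subgroups of index $p$ in $N$ that are normal in $F$ are the kernels of the non-zero elements of $E(N)$. Every $z\in E(N)$ induces maps $z_j\colon Y_j(N)\to(\overline P_j)_F=\DD$. Also, \eqref{layers} gives exact sequences
\begin{equation}
\label{Y sequence}
0\longrightarrow K_j(N)\longrightarrow Y_1(N)\longrightarrow Y_j(N)\longrightarrow Y_{j-1}(N)\longrightarrow0,
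\end{equation}
which define the submodules $K_j(N)$.

\begin{dfn}
For $1\le j\le t$, we consider the following subspaces of $E(N)$:
\begin{align*}
T_j(N)&=\{z\mid z_1\text{ vanishes on }K_j(N)\},\\
U_j(N)&=\{z\mid z_j(\eta)=0\text{ for all }\eta\in Y_j(N)\text{ with }p^{e-1}\eta=0\}.
\end{align*}
In particular, $T_1(N)=E(N)$.
\end{dfn}

\begin{lem}
\label{dimensions}
For $1\le j\le t$, the following hold:
\begin{enumerate}
\item $y_j(N)\le j\,y_1(N)\le j\Lambda(i)$.
\item $\dim T_j(N)\le y_j(N)-y_{j-1}(N)$.
\item $\dim U_j(N)\le\Lambda(i)/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $G=F/N$. By Hopf's formula, $N/[N,F]\cong\Z^d\oplus M(G)$, where $M(G)$ is the Schur multiplier. Gasch\"utz, Neub\"user and Yen \cite{GNY} proved that $|M(G)|\le|M(G/G')|\,|G'|^{d-1}$ for a $d$-generator finite $p$-group. Since $|M(G/G')|\le|G/G'|^{(d-1)/2}$, we get $|M(G)|\le p^{(d-1)i}$. Now $Y_1(N)=N/[N,F]\otimes R$, and (i) follows from \eqref{Y sequence}.

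Let $M$ be a submodule of $Y_j(N)$. Since $Y_j(N)$ maps onto $N/[N,F]\otimes\DD$, any $a$ linearly independent elements $z\in E(N)$ with $z_j(M)=0$ define a surjection $Y_j(N)/M\to\DD^a$. Thus $a\le\ell(Y_j(N)/M)$. Applied to $K_j(N)\le Y_1(N)$, this proves (ii). It also gives
\[
\dim U_j(N)\le\ell(p^{e-1}Y_j(N))\le y_j(N)/e,
\]
since $p^eY_j(N)=0$ and the lengths of the factors $p^aY_j(N)/p^{a+1}Y_j(N)$ do not increase with $a$. As $e=4t$, we obtain (iii).
\end{proof}

Next we examine the effect of one step along a chain of normal subgroups.

\begin{pro}
\label{step}
Let $0\ne z\in E(N)$, let $N_z$ be the kernel of $z$ in $N$, and let $1\le j\le t$. Then
\[
y_j(N_z)-y_j(N)-(d-1)j\le
\begin{cases}
1&\text{in all cases,}\\
0&\text{if }z\notin U_j(N),\\
-1&\text{if }j<t\text{ and }z\notin U_j(N)\cup T_{j+1}(N).
\end{cases}
\]
\end{pro}

\begin{proof}
Put $A=N^{\ab}$ and $A_z=N_z/[N,N]$. Since $N/N_z$ is cyclic, we have $[N,N]=[N_z,N]$. As $N$ acts trivially on $P_j$, it follows that $Y_j(N_z)=(A_z\otimes P_j)_F$. Let $C$ be the image of $A_z\otimes P_j$ in $A\otimes P_j$, so that there is an exact sequence
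\[
0\longrightarrow C\longrightarrow A\otimes P_j\xrightarrow{\ z\ }\overline P_j\longrightarrow0.
\]
Since $F$ is free of rank $d$, we have $\ell(H_1(F,\overline P_j))-\ell(H_0(F,\overline P_j))=(d-1)j$. The long exact sequence in homology then gives
\begin{equation}
\label{length C}
\ell(C_F)=y_j(N)+(d-1)j-\varepsilon,
\end{equation}
where $\varepsilon$ is the length of the image of $z_*\colon H_1(F,A\otimes P_j)\to H_1(F,\overline P_j)$.

Let us determine the kernel of the surjection $Y_j(N_z)\to C_F$. Choose a basis of the free abelian group $A$ with exactly one element $\alpha$ outside $A_z$. The kernel of $A_z\otimes P_j\to C$ is $(p\alpha)\otimes p^{e-1}P_j$. Let $\mu\colon Y_j(N)\to Y_j(N_z)$ be induced by multiplication by $p$, viewed as a map $A\to A_z$. Because $p^eP_j=0$, the map $p^{e-1}\mu$ vanishes on the image of $A_z\otimes P_j$, which is $\ker z_j$. So the kernel of $Y_j(N_z)\to C_F$ is the image of $p^{e-1}\mu$, and its length is at most $\ell(\DD)=1$. If $z\notin U_j(N)$, then the simple module $Y_j(N)/\ker z_j$ is generated by the image of an element killed by $p^{e-1}$, and so $p^{e-1}\mu=0$. Together with \eqref{length C}, this proves the first two bounds.

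For the third one, we show that $\varepsilon\ge1$ if $z\notin T_{j+1}(N)$. Consider \eqref{layers} with $j+1$ in place of $j$. Tensoring it with $A$ and with $\F_p$, we get connecting homomorphisms
\[
\partial\colon H_1(F,A\otimes P_j)\to Y_1(N)
\quad\text{and}\quad
\overline\partial\colon H_1(F,\overline P_j)\to\DD
\]
such that $z_1\partial=\overline\partial z_*$. The image of $\partial$ is $K_{j+1}(N)$, on which $z_1$ does not vanish. Hence $z_*\ne0$.
\end{proof}

The last result of the section is the place where Section \ref{sec:lie} is used.

\begin{thm}
\label{defect}
If $i\le n$ and $\dim E(N)\ge3n/8$, then $y_t(N)\le t\Lambda(i)-n/8$.
\end{thm}

\begin{proof}
Write $y_1=y_1(N)$, $\rho=\dim E(N)$ and $\OO_e=\OO/p^e\OO$. The $\OO$-module $M=N/[N,F]\otimes\OO_e$ has length $y_1$, and $pM$ has length $y_1-\rho$.

Let $Q$ be as in Lemma \ref{induced}. In a suitable basis, the elements $x_l-1$ act on $Q$ by strictly lower block triangular matrices, with diagonal blocks of sizes $b_1,\ldots,b_t\ge0$ adding up to $b-1$. Lift them to matrices of the same shape over $\OO_e$. Since $F$ is free, this defines an $\OO_eF$-module $\widetilde Q$. Put $Y=(N^{\ab}\otimes\widetilde Q)_F$.

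We have $Y/pY=(N^{\ab}\otimes Q)_F$. So $Y$, and with it every section of $Y$, can be generated over $\OO$ by at most $(b-1)n/(8t)$ elements. Furthermore, $Y$ has a series with factors $Z_1,\ldots,Z_t$, where $Z_j$ is a quotient of $M^{b_j}$. By adding the lengths of all $Z_j/pZ_j$ and $pZ_j$, we see that the length of $Y$ is at most
\[
(b-1)(n/8+y_1-\rho).
\]
Let $\widehat Q$ be the direct sum of $\widetilde Q$ and a trivial module $\OO_e^{\,tb-(b-1)}$. Its basis can be ordered so that the $x_l-1$ are strictly lower block triangular, with $t$ diagonal blocks of size $b$. The length of $(N^{\ab}\otimes\widehat Q)_F$ is at most
\begin{equation}
\label{special length}
tb\,y_1-(b-1)(\rho-n/8)\le b\,(t\,y_1-n/8),
\end{equation}
since $\rho-n/8\ge n/4$ and $b-1\ge b/2$.

Now $\OO\langle u,v\rangle/(uv-\zeta vu,u^b-1,v^b-1)$ is isomorphic to the matrix ring $M_b(\OO)$, by sending $u$ to $\operatorname{diag}(1,\zeta,\ldots,\zeta^{b-1})$ and $v$ to a cyclic shift. Therefore we can choose an $\OO$-algebra homomorphism $\theta\colon\mathbf C\to\OO$, with $\theta(u^b)=\theta(v^b)=1$, that turns each $X_l$ into a lift of the matrix of $x_l-1$ on $\widehat Q$. Consider the finitely presented $\mathbf C$-module
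\[
\mathbf Y=\big(N^{\ab}\otimes(\mathbf A/p^e\mathbf A)^t\big)_F.
\]
Its base change to $\mathbf C_{(p)}$ is $Y_t(N)$, and its base change along $\theta$ is the sum of $b$ copies of $(N^{\ab}\otimes\widehat Q)_F$. Over a discrete valuation ring, the length of a finitely generated torsion module is the least valuation of a maximal minor of a presentation matrix. If a minor is divisible by $p^a$ in $\mathbf C$, then so is its image under $\theta$. Hence the length of the first base change is at most that of the second. By \eqref{special length},
\[
b^2y_t(N)\le b^2(t\,y_1-n/8),
\]
and the result follows from Lemma \ref{dimensions}(i).
\end{proof}

\section{Families of Beauville and non-Beauville $p$-groups}
\label{sec:families}

We turn to the construction of many normal subgroups. A familiar way to do this is to count subspaces of a single factor $D_k/D_{k+1}$; see for example \cite{HL}. The constructions in \cite{J} and \cite{FGV} use instead sections that are free modules over the group algebra of a cyclic group. Here we use a section that is free over a truncation of $\F_pF$ itself. Let $\Delta$ be the augmentation ideal of $\F_pF$.

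\begin{lem}
\label{free quotient}
Put $h=h(k)=\lfloor\frac13\log_dk\rfloor$ and $A=\F_pF/\Delta^h$. As $k$ tends to infinity, the $A$-module $M=D_k/D_{k+h}$ has a free quotient of rank $(1+o(1))d^k/k$.
\end{lem}

\begin{proof}
The group $M$ is elementary abelian, since $h\le k$, and $\Delta^hM=0$. We have $\dim A=1+d+\cdots+d^{h-1}\le k^{1/3}$. The submodule $\Delta M$ lies in $D_{k+1}/D_{k+h}$, and its associated graded space contains the components of the free Lie algebra of all degrees $k+1,\ldots,k+h-1$. By \eqref{witt}, the minimum number of generators of $M$ is
\[
g=d^k/k+O(hd^{(k+h)/2}),
\]
and
\[
\dim M=\sum_{j=0}^{h-1}\frac{d^{k+j}}{k+j}+O(hd^{(k+h)/2})=g\dim A\cdot(1+O(h/k)).
\]
Thus the kernel $S$ of a surjection $A\otimes\F_p^{\,g}\to M$ has dimension $O(ghk^{-2/3})$. Every element of $A\otimes\F_p^{\,g}$ lies in $A\otimes V$ for some subspace $V$ of dimension at most $\dim A$. Applying this to a basis of $S$, we find that $S\le A\otimes V_0$ with $\dim V_0=O(ghk^{-1/3})=o(g)$. Then $M$ maps onto $A\otimes(\F_p^{\,g}/V_0)$.
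\end{proof}

For large $n$, let $k=k(n)$ be the least integer such that $h(k)d^k/k\ge3n$, and put $h=h(k)$. Then $k=O(\log n)$, the number $h$ has the order of magnitude of $\log\log n$, and $d^k/k=O(n/h)$.

\begin{pro}
\label{many}
Let $W$ be a normal subgroup of $F$ of index $p^\omega$, with $\omega\le\sqrt n$. Then the number of normal subgroups $N$ of index $p^n$ in $F$ such that
\begin{equation}
\label{sandwich}
W\cap D_{2k}\le N\le W\cap D_k
\end{equation}
is at least $p^{(d-1)n^2/2-O(n^2/\log\log n)}$, uniformly in $W$.
\end{pro}

\begin{proof}
By Lemma \ref{free quotient}, $D_k/D_{k+h}$ maps onto $A^\tau$ with $\tau\ge2n/h$. The image of $W\cap D_k$ in $A^\tau/\Delta A^\tau=\F_p^{\,\tau}$ has codimension at most $\omega$, so it projects onto some set of $\tau-\omega$ coordinates. By Nakayama's lemma, we get an $F$-equivariant surjection $W\cap D_k\to A^{\tau-\omega}$, whose kernel contains $W\cap D_{2k}$. By \eqref{witt}, the number $n_1=n-\log_p|F:W\cap D_k|$ is $n-O(n/h)$. It is then enough to find sufficiently many submodules of codimension $n_1$ in $A^{\tau-\omega}$.

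Write $n_1=a_1+\cdots+a_h$ with $\lceil n_1/h\rceil=a_1\ge\cdots\ge a_h\ge0$, and let $B=B_1\oplus\cdots\oplus B_h$ be an $\F_p$-space with $\dim B_j=a_j$. Fix an endomorphism $\varphi_1$ of $B$ that maps each $B_j$ onto $B_{j+1}$, where $B_{h+1}=0$. Since $\tau-\omega\ge a_1$, we can also fix a family of $\tau-\omega$ vectors spanning $B_1$. Let $\varphi_2,\ldots,\varphi_d$ be arbitrary endomorphisms that map each $B_j$ into $B_{j+1}\oplus\cdots\oplus B_h$. Letting $x_l$ act as $1+\varphi_l$ makes $B$ an $A$-module, and the chosen vectors define a surjection $A^{\tau-\omega}\to B$.

If two choices give the same kernel, then they are conjugate under an automorphism of the space $B$ that fixes $B_1$ pointwise and commutes with $\varphi_1$. Such an automorphism is the identity. So the logarithm to base $p$ of the number of different kernels is
\[
(d-1)\sum_{j<l}a_ja_l=\frac{d-1}{2}\Big(n_1^2-\sum_ja_j^2\Big)=\frac{d-1}{2}\,n^2-O(n^2/h).
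\qedhere
\]
\end{proof}

The subgroup $W$ allows us to prescribe whether $F/N$ is a Beauville group. As in \cite{FGV}, we either lift a Beauville structure from a quotient in which the orders of the elements are preserved, or force many cyclic subgroups to meet.

\begin{pro}
\label{beauville}
Let $F=\langle x,y\rangle$ have rank $2$, and let $q$ be the least power of $p$ with $q\ge\max\{2k,16\}$. Suppose that the normal subgroup $N$ satisfies \eqref{sandwich}, and put $G=F/N$. Then:
\begin{enumerate}
\item If $W=S^p[S,S]$, where $S=F^q[F,F]$, then $G$ is a Beauville group.
\item If $W$ is the kernel of the homomorphism $\chi\colon F\to\Z/pq\Z$ given by $\chi(x)=1$ and $\chi(y)=0$, then $G$ is not a Beauville group.
\end{enumerate}
In both cases, $\log_p|F:W|=O(\log^2n)$.
\end{pro}

\begin{proof}
Note that $g^q\in D_{2k}$ for every $g\in F$. The indices of the two subgroups $W$ are $q^2p^{q^2+1}$ and $pq$, and $q=O(\log n)$. This gives the last assertion.

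(i) Put $u=x^2y$ and $v=x^3y^2$. These elements generate $F^{\ab}$, so their images generate the $p$-group $G$. We show that the pairs $(x,y)$ and $(u,v)$ satisfy the Beauville condition.

The group $S/W$ is the space of $1$-cycles, with coefficients in $\F_p$, of the Cayley graph of $F/S=(\Z/q\Z)^2$, and $F$ acts on it by translations. Let $g$ be one of the positive words $x,y,xy,u,v,uv$, and let $(\alpha,\beta)$ be its pair of exponent sums. Then $\alpha$ and $\beta$ are coprime and $\alpha\beta\le15<q$. We claim that the closed path spelled by $g^q$ is simple. It consists of the translates of the path of $g$ by the $q$ different multiples of $(\alpha,\beta)$. A repeated vertex would thus give a pair $(\alpha',\beta')\ne(0,0),(\alpha,\beta)$, with $0\le\alpha'\le\alpha$ and $0\le\beta'\le\beta$, that is a multiple of $(\alpha,\beta)$ modulo $q$. Then $\alpha'\beta-\alpha\beta'$ is divisible by $q$, and so it is zero. This contradicts the coprimality of $\alpha$ and $\beta$.

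Hence the cycle $g^qW$ is supported on exactly $(\alpha+\beta)q$ edges. These numbers are $q,q,2q$ for $x,y,xy$, and $3q,5q,8q$ for $u,v,uv$. They do not change under translations or under multiplication by non-zero scalars. Now $g^q\notin W$ and $g^{pq}\in W\cap D_{2k}\le N$, so $g^qN$ generates the subgroup of order $p$ of $\langle gN\rangle$. No subgroup of order $p$ arising from the first pair is conjugate to one arising from the second, because their images in $F/W$ are not conjugate.

(ii) We have $D_{2k}\cap N=D_{2k}\cap W$, so the image of $D_{2k}$ in $G$ is cyclic. If $\chi(g)$ is a unit, then $g^qN$ is a non-trivial element of this cyclic $p$-group, and so $\langle gN\rangle$ contains its unique subgroup of order $p$. Since every generating pair of $G$ contains the image of such an element $g$, the Beauville condition cannot hold.
\end{proof}

\section{Asymptotics}
\label{sec:asymptotics}

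We return to the notation of Section \ref{sec:generic}, and we set $m=\lfloor n/(8t)\rfloor$. By a \emph{chain\/} we mean a sequence
\[
\Gamma=N_{n_0}>N_{n_0+1}>\cdots>N_{n'}
\]
of normal subgroups of $F$ with $|F:N_i|=p^i$, where $n\le n'\le n+n_0$. For each $i<n'$, the subgroup $N_{i+1}$ is the kernel of an element $z^{(i)}\in E(N_i)$, unique up to scalars. Recall from \eqref{index gamma} that $n_0<n/2$ for large $n$.

\begin{dfn}
An index $i$ with $n/2\le i<n$ is \emph{constrained\/} for a chain if $z^{(i)}$ belongs to one of the subspaces $T_j(N_i)$ or $U_j(N_i)$, $1\le j\le t$, whose dimension is at most $\Lambda(i)-m$. The other indices in this range are \emph{unconstrained\/}.
\end{dfn}

\begin{lem}
\label{constrained}
If $n$ is large, then every chain has at least $n/8$ constrained indices.
\end{lem}

\begin{proof}
Define the defects $\delta_j(i)=j\Lambda(i)-y_j(N_i)$, which are non-negative integers by Lemma \ref{dimensions}(i), and put
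\[
\Psi(i)=\min_{1\le j\le t}\big(\delta_j(i)+(t-j)m\big)\ge0.
\]
Since $\Lambda(i+1)=\Lambda(i)+d-1$, Proposition \ref{step} gives $\Psi(i+1)\ge\Psi(i)-1$ for all $i$. We claim that, if $i$ is unconstrained, then
\begin{equation}
\label{progress}
\Psi(i)<tm\qquad\text{and}\qquad\Psi(i+1)\ge\Psi(i)+1.
\end{equation}

Indeed, $z^{(i)}\in T_1(N_i)=E(N_i)$, and so
\[
y_1(N_i)\ge\dim E(N_i)>\Lambda(i)-m\ge3n/8.
\]
Hence $\delta_1(i)<m$, which proves the first inequality in \eqref{progress}. Also, Theorem \ref{defect} gives $\delta_t(i)\ge n/8\ge tm$, so the minimum defining $\Psi(i)$ is not attained at $j=t$.

By Lemma \ref{dimensions}(iii), every $U_j(N_i)$ has dimension at most $\Lambda(i)/4\le\Lambda(i)-m$. Thus $z^{(i)}$ lies in none of them, and $\delta_j(i+1)\ge\delta_j(i)$ for all $j$, by Proposition \ref{step}. Now let $j<t$ be any index at which the minimum is attained. Then $\delta_{j+1}(i)-\delta_j(i)\ge m$, and Lemma \ref{dimensions}(ii) yields
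\[
\dim T_{j+1}(N_i)\le y_{j+1}(N_i)-y_j(N_i)\le\Lambda(i)-m.
\]
So $z^{(i)}\notin T_{j+1}(N_i)$, and Proposition \ref{step} gives $\delta_j(i+1)\ge\delta_j(i)+1$. This completes the proof of \eqref{progress}.

Let $\alpha$ and $\beta$ be the numbers of constrained and unconstrained indices, so that $\alpha+\beta=\lfloor n/2\rfloor$. If $\beta>0$ and $i$ is the last unconstrained index, then
\[
\beta-1-\alpha\le\Psi(i)\le tm-1.
\]
In any case $\beta\le\alpha+n/8$, and consequently $\alpha\ge n/8$.
\end{proof}

\begin{thm}
\label{upper}
For all sufficiently large $n$, the number of normal subgroups of index $p^n$ in $F$ is at most
\[
p^{\frac{d-1}{2}n^2-\frac{n^2}{100t}}.
\]
\end{thm}

\begin{proof}
We first count chains. Fix $n'$ and the set of constrained indices; this can be done in at most $(n_0+1)2^n$ ways. Given $N_i$, there are at most $|E(N_i)|\le p^{\Lambda(i)}$ possibilities for $N_{i+1}$, and at most $2t\,p^{\Lambda(i)-m}$ if $i$ is constrained. By \eqref{size of t} and \eqref{index gamma},
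\[
\sum_{i=n_0}^{n'-1}\Lambda(i)\le\frac{d-1}{2}\,n^2+n^{1+o(1)}.
\]
It follows from Lemma \ref{constrained} that the logarithm to base $p$ of the number of chains is at most
\[
\frac{d-1}{2}\,n^2-\frac{mn}{8}+n^{1+o(1)}=\frac{d-1}{2}\,n^2-(1+o(1))\frac{n^2}{64t}.
\]

Now let $N$ be any normal subgroup of index $p^n$. Then $F/(N\cap\Gamma)$ is a $p$-group of order $p^{n'}$ with $n\le n'\le n+n_0$, and so $N\cap\Gamma$ is the last term of a chain. The subgroup $N/(N\cap\Gamma)$ has order at most $p^{n_0}$, so it can be generated by $n_0$ elements. Therefore at most $p^{n_0(n+n_0)}$ subgroups $N$ have the same intersection with $\Gamma$. Since $n_0(n+n_0)=n^{1+o(1)}$, the result follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Every $d$-generator group of order $p^n$ is isomorphic to $F/N$ for at least one and at most $p^{dn}$ normal subgroups $N$. The first inequality for $f_d(p^n)$ then follows from Theorem \ref{upper} and \eqref{size of t}. It implies the same inequality for $\bea(p^n)$ and $\nbea(p^n)$, since these numbers are at most $f_2(p^n)$.

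The second inequality for $f_d(p^n)$ follows from Proposition \ref{many} with $W=F$. For $\bea(p^n)$ and $\nbea(p^n)$, we apply that proposition to the subgroups $W$ given in (i) and (ii) of Proposition \ref{beauville}, respectively.
\end{proof}

\end{document}
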